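\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\cP{\mathcal P}
\def\Aut{{\rm Aut}}
\def\ov{\overline}
\def\be{\mathbf e}

\begin{document}
\title{Nilpotent groups, minimal subshifts and complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finitely generated virtually nilpotent group $G$ we construct a
minimal subshift $(X,\sigma)$ of polynomial complexity whose full
automorphism group is $\langle\sigma\rangle\times G$. Together with a
theorem of Cyr and Kra, this solves the realization problem for such
subshifts among finitely generated virtually torsion-free groups. For graded
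nilpotent groups we compute the exponent of the complexity. It follows that
the complexity thresholds of Cyr, Franks, Kra and Petite have the optimal
exponent in every nilpotency step.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the groups that occur as the full automorphism group of
a minimal subshift of polynomial complexity. We begin with the origin of the
problem and a sketch of the method, and then describe the results.

\subsection{Motivations}

A {\it subshift} is a nonempty closed subset $X$ of $A^{\Z}$, with $A$
finite, which is invariant under the shift $\sigma$. Its {\it complexity}
$P_X(n)$ is the number of words of length $n$ in $X$. The group of
homeomorphisms of $X$ commuting with $\sigma$ is denoted by $\Aut(X)$.

The first motivation is the \emph{realization problem} of Donoso, Durand,
Maass and Petite \cite[Question 6.1]{DDMP}: which groups arise from
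automorphism groups of minimal subshifts? Since $\sigma$ is central, one
considers $\Aut(X)/\langle\sigma\rangle$. Every finite group occurs
\cite{DDMP}, and there are many abelian examples \cite{BLR,DDMP2,Sa}. However,
as Callard and Salo point out \cite[Section 7]{CS}, all the examples in the
literature are locally virtually abelian. There are non-abelian examples when
the acting group is itself non-abelian \cite{GP}, but here the acting group
is always $\Z$.

\medskip

The second motivation comes from the known restrictions. Cyr and Kra
\cite{CK} proved that if $X$ is minimal of polynomial complexity, then every
finitely generated torsion-free subgroup of $\Aut(X)$ is virtually nilpotent.
They left open whether this is optimal, or whether these groups are always
virtually abelian. Cyr, Franks, Kra and Petite \cite{CFKP} bounded the step
in terms of the complexity. For instance, the groups are virtually abelian
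when $P_X(n)=o(n^5)$.

\medskip

A related result concerns nilsystems. Dong, Donoso, Maass, Shao and Ye
\cite[Section 7]{DDMSY} showed that inverse limits of nilsystems have
polynomial complexity. Our construction also involves an inverse limit. A nilpotent group law is polynomial
in Mal'cev coordinates, so that $O(\log N)$ digits describe a piece of orbit
of length $N$. We use this
fact to build systems. A clock which follows a nilpotent group up to distance
$N$ has $O(\log N)$ digits, and one update costs $(\log N)^{O(1)}$
operations. This is so little that a much smaller clock can schedule the
update. An entire inverse limit of clocks then fits into one finite alphabet.
The resulting minimal system is compared with
the inverse limit through proximal pairs.

\subsection{Main results of the paper}

We prove that for every finitely generated virtually nilpotent group $G$
there is an infinite minimal subshift $X$ of polynomial complexity with
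$$\Aut(X)=\langle\sigma\rangle\times G$$
(Theorem \ref{main}). Consequently, a finitely generated virtually
torsion-free group is isomorphic to $\Aut(X)/\langle\sigma\rangle$ for such a
subshift if and only if it is virtually nilpotent (Corollary \ref{iff}). Thus
the theorem of Cyr and Kra is optimal.

For a graded group of homogeneous dimension $D$ we obtain
$P_X(n)=n^{D+1+o(1)}$ (Theorem \ref{sharp}). For the Heisenberg group this is
$n^{5+o(1)}$, and more generally none of the exponents in the theorem of
\cite{CFKP} can be increased (Corollary \ref{threshold}). The Heisenberg
example also shows that the automorphism group of a minimal subshift can
contain a distorted element, as asked in \cite[Question 7.1]{CS}.

Several ingredients have a history. Hierarchies of automata, each simulating
the next, are due to G\'acs \cite{Ga} and to Durand, Romashchenko and Shen
\cite{DRS}, and Hochman \cite{H} used them to construct an automorphism which
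propagates information slowly. Undoing a computation to free its memory is
Bennett's idea \cite{B}. To get minimality we let the phase of the clocks
jump, as in the generalized Morse sequences of Keane \cite{K} and the
realization of finite groups in \cite{DDMP}. The two main steps here are a
simulation with nilpotent time in which neighboring blocks have
\emph{unrelated} clocks, and a rigidity argument which excludes all unwanted
automorphisms.

\subsection{Organization of the paper}

Section \ref{pre} contains the background and Section \ref{sim} one step of
the simulation. The subshift is built in Section \ref{tow}, its automorphism
group is determined in Section \ref{aut}, and its complexity is computed in
Section \ref{com}. Section \ref{dis} gives the consequences. One verification
from Section \ref{sim} is postponed to the Appendix.

\section{Preliminaries}\label{pre}

\subsection{Subshifts and automorphisms}

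By the Curtis--Hedlund--Lyndon theorem every $\Phi\in\Aut(X)$ has a {\it
radius} $r$: the letter $(\Phi x)_i$ is a function of
$x_{i-r}\ldots x_{i+r}$. We say that $X$ has {\it polynomial complexity} if
$P_X(n)=O(n^d)$ for some $d$.

\begin{lem}\label{easy}
\begin{enumerate}
\item If there are arbitrarily long words occurring in every point of a
subshift $Y$, then $Y$ has a unique minimal subset. It is invariant under
$\Aut(Y)$.
\item Let $X$ be minimal and $\Phi\in\Aut(X)$. If some $x$ agrees with
$\Phi x$ on arbitrarily long intervals, then $\Phi$ is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Two subshifts with arbitrarily long common words intersect, and
automorphisms permute the minimal subsets. (2) A suitable limit of shifts of
$x$ is fixed by $\Phi$, and the set of fixed points is closed and invariant.
\end{proof}

The next theorem is used only in Section \ref{dis}.

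\begin{thm}\label{known}
Let $X$ be an infinite minimal subshift and $H$ a finitely generated
torsion-free subgroup of $\Aut(X)$.
\begin{enumerate}
\item \cite[Theorem 1.2]{CK} If $X$ has polynomial complexity, then $H$ is
virtually nilpotent.
\item \cite[Section 4]{CFKP} If $d\ge1$ and
$P_X(n)=o(n^{(d+1)(d+2)/2+2})$, then $H$ is virtually nilpotent of step at
most $d$.
\end{enumerate}
\end{thm}

\subsection{Graded nilpotent groups}

\begin{de}
A {\it graded group} with integer weights $1\le w_1\le\dots\le w_m=w$ is a
group $U$ with underlying set $\Z^m$ and law
$$(xy)_i=x_i+y_i+Q_i(x,y).$$
Here $Q_i$ is an integer polynomial, homogeneous of degree $w_i$ when
$x_j,y_j$ have degree $w_j$, and each of its monomials contains both an
$x$-variable and a $y$-variable. The {\it homogeneous dimension} of $U$ is
$D=\sum_iw_i$.
\end{de}

The unitriangular group ${\rm UT}_n(\Z)$ is graded, the entry $(a,b)$ having
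weight $b-a$. For $n=3$ it is the Heisenberg group, and $D=4$.

Let $F$ be a finite group of weight-preserving permutations of the
coordinates which are automorphisms of $U$, and put $E=U\rtimes F$. The
identity is denoted by $e$ and the coordinate vectors by $\be_i$. The {\it
norm} $|g|$ of $g=(x,\varphi)\in E$ is the least integer $r\ge0$ with
$|x_i|\le r^{w_i}$ for all $i$. The dilation $\delta_N(x)=(N^{w_i}x_i)_i$ is
an endomorphism of $U$. We set
$$\Gamma(N)=\delta_N(U),\qquad
\Delta(N)=\{x\in U: N\text{ divides every }x_i\}.$$
Since $\Delta(N)$ is the kernel of reduction modulo $N$, it is normal in $E$.
Also $\Delta(N^w)\subset\Gamma(N)\subset\Delta(N)$.

\begin{lem}\label{group}
There is an integer $C\ge1$ such that the following hold.
\begin{enumerate}
\item $|g^{-1}|\le C|g|$ and $\big||gh|-|h|\big|\le C|g|$ for all $g,h\in E$.
\item Each coset $g\Gamma(N)$ contains exactly one $(x,\varphi)$ with
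$0\le x_i<N^{w_i}$ for all $i$, called its \emph{representative}. Thus
$[E:\Gamma(N)]=|F|N^D$. Nontrivial elements of $\Gamma(N)$ have norm at least
$N$.
\item The elements of norm at most $5N$ in the coset with representative
$u_0$ are among the $u_0\delta_N(y)$ with $|y|\le5+C^2$.
\item With coordinates written in binary, products, inverses, norms and
representatives are computable in polynomial time.
\item The $\be_i$ generate $U$. If $a_1,\dots,a_m$ are prime to $N$, then the
vectors $a_i\be_i$ generate $U/\Delta(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
The polynomial $Q_i$ involves only coordinates of weight less than $w_i$.
Solving $xx^{-1}=e$ one coordinate at a time, we see that $(x^{-1})_i$ is an
integer polynomial, homogeneous of degree $w_i$. So $|x^{-1}|\le C_0|x|$ for
some integer $C_0$. If $C_0$ is large, then also
$$|(xy)_i|\le|y|^{w_i}+C_0\sum_{l=1}^{w_i}|x|^l|y|^{w_i-l}
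\le(|y|+C_0|x|)^{w_i}.$$
As $F$ preserves the norm, $|gh|\le|h|+C_0|g|$ on $E$. Applying this to
$h=g^{-1}(gh)$ gives (1) with $C=C_0^2$.

The $i$-th coordinate of $x\delta_N(y)$ is $N^{w_i}y_i$ plus a function of
$x,y_1,\dots,y_{i-1}$. So the representative exists, is unique, and is found
by $m$ Euclidean divisions. This gives (2) and (4). For (3), note that
$|u_0^{-1}u|\le(5+C^2)N$ when $|u|\le5N$. Finally, $x\mapsto x_i$ is a
homomorphism on the subgroup $x_1=\dots=x_{i-1}=0$, and (5) follows by
descending induction on $i$.
\end{proof}

\subsection{The inverse limit}

Let $\widehat E$ be the inverse limit of the finite groups $E/\Delta(N)$. It
contains $E$ and acts on every $E/\Gamma(N)$. A bar denotes closure in
$\widehat E$. The open subgroups $\ov{\Gamma(N)}$ form a basis of
neighborhoods of $e$. We call $G\le E$ {\it closed} if $\ov G\cap E=G$.

\begin{lem}\label{embed}
Every finitely generated virtually nilpotent group $G$ is isomorphic to a
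closed subgroup of some $E$.
\end{lem}

\begin{proof}
We use classical facts, found in \cite{KM,Se}. The group $G$ has a
torsion-free nilpotent normal subgroup $G_0$ of finite index, and $G_0$
embeds in some ${\rm UT}_n(\Z)$ with $n\ge2$. By the Kaloujnine--Krasner
theorem $G$ embeds in the wreath product of $G_0$ by $F=G/G_0$. Hence it
embeds in $E={\rm UT}_n(\Z)^F\rtimes F$.

Here $\Gamma(N)$ is generated by the elements
$\delta_N(\be_i)=\be_i^{N^{w_i}}$, which are $N$-th powers. So a normal
subgroup of index $N$ contains $\Gamma(N)$, and $\widehat E$ is the profinite
completion of $E$. By a theorem of Mal'cev, every subgroup of a virtually
polycyclic group is closed in the profinite topology.
\end{proof}

\subsection{Fields and rules}

Let $A=\{0,1\}^b$. A {\it field} is a map $c:E\times\Z\to A$. We call $h\in E$
a {\it time} and $i\in\Z$ a {\it site}. A {\it rule of range $R$} is a map
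$f:\{g\in E:|g|\le R\}\times A^3\to A$. The field $c$ {\it obeys} $f$ if
$$c(gh,i)=f\big(g,c(h,i-1),c(h,i),c(h,i+1)\big)$$
for all $h$, all $i$ and all $|g|\le R$.

A {\it circuit of size $s$} for $f$ is a list of wires $1,\dots,s$. Each wire
is an input bit, or a Boolean function of at most two earlier wires, its {\it
arguments}. We require that the first $3b$ wires be the bits of the three
letters, in order. The last $b$ wires are the output bits, in reverse order,
and each of them copies an earlier wire. Recall that a polynomial time
algorithm gives circuits of polynomial size.

\section{Simulation with nilpotent time}\label{sim}

In this section we encode a field $c'$ in a field $c$, using a block of $M$
sites for each letter. A block stores its letter only for the nearby times of
a sparse net in $E$. As time approaches a new point of the net, the block
computes the new letter from an old one. As time moves away, it undoes the
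computation.

Let $n_0$ be the number of $y\in U$ with $|y|\le5+C^2$, and put
$$K=3n_0^2,\qquad B=5K+4.$$
Fix positive integers $R,M,M',N,N'$, called the {\it parameters}, with
\begin{equation}\label{par}
N\mid N',\qquad M'\le N',\qquad N\ge6CRM,
\end{equation}
and put $R'=7C^2N$. The data of the construction are:
\begin{itemize}
\item a rule $f'$ of range $R'$ on $\{0,1\}^b$, where $b\ge B$, with a circuit
whose size $s$ satisfies
\begin{equation}\label{room}
M\ge(B+3)(s+20);
\end{equation}
\item a field $c'$ obeying $f'$;
\item for each $j\in\Z$, an arbitrary {\it label} $r_j\in[0,M')$ and an
arbitrary {\it clock} $z_j\in E/\Gamma(N')$.
\end{itemize}
{\it Block $j$} is the interval $[jM,(j+1)M)$. A site $i$ of this block has
{\it address} $r_jM+i-jM$. We write $q_j(h)$ for the coset of $\Gamma(N)$
containing $hz_j$.

\subsection{Tasks}

A {\it task} of block $j$ at time $h$ is a pair $(u,u')$ with
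$$u\in q_j(h),\quad|u|\le2N,\qquad
u'\in q_{j-1}(h)\cup q_j(h)\cup q_{j+1}(h),\quad|u'|\le5N.$$
There are at most $K$ of them, by Lemma \ref{group}(3). The element
$v=u'^{-1}u$ has norm at most $2N+5C^2N\le R'$. The task consists in
evaluating the circuit of $f'$ on the input
\begin{equation}\label{input}
v,\qquad c'(u^{-1}h,j-1),\qquad c'(u^{-1}h,j),\qquad c'(u^{-1}h,j+1).
\end{equation}
This gives a value to every wire, and the output is $c'(u'^{-1}h,j)$.

The {\it progress} $t(u,u')$ is the integer in $[0,6M]$ nearest to
$$\Big\lfloor\frac{\min(2N-|u|,\ 5N-|u'|)}{CR}\Big\rfloor.$$
A task is {\it complete} if its progress is $6M$. By \eqref{par}, this is the
case when $|u|\le N$ and $|u'|\le4N$.

\subsection{Laying out a task}

A task of block $j$ uses {\it positions} $p=0,\dots,6M-1$. Position $p$ lies
over the site $(j-1)M+p$ if $p<3M$, and over the site $(j+5)M-1-p$ otherwise.
So the positions cross the blocks $j-1,j,j+1$ from left to right and come
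back.

Define {\it marks} $\xi_1<\dots<\xi_s<M$ by
$$\xi_a=a(s+20)\quad(a\le B+1),\qquad\xi_a=\xi_{a-1}+1\quad(a>B+1).$$
The site $jM+\xi_a$ is called mark $a$ of block $j$. Each wire $a$ has a {\it
station} $p_a$, as follows.
\begin{itemize}
\item For input bit $n$ of $c'(u^{-1}h,j+l)$ it is $(l+1)M+\xi_n$. This lies
over mark $n$ of block $j+l$.
\item For output bit $n$ it is $5M-1-\xi_n$. This lies over mark $n$ of block
$j$.
\item For any other wire $a$ it is $2M+\xi_a$.
\end{itemize}
Then $p_1<\dots<p_s<5M$.

The value of wire $a$ is produced at its station at progress $p_a+a$. It then
travels forward at unit speed and leaves a copy wherever it is needed.
Precisely, at progress $t$ the {\it content} of position $p$ consists of:
\begin{itemize}
\item a {\it moving bit}, the value of wire $a=t-p$, provided that
$1\le a\le s$ and $p_a\le p$;
\item if $p=p_n$ is a station, {\it stored bits}, the values of those wires
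$a$ among $n$ and its arguments for which $t\ge p+a$.
\end{itemize}
At progress $0$ all contents are empty. In a complete task every output
station stores its bit. Let $u_0$ be the representative of $q_j(h)$. Looking
at the complete task $(u_0,u')$, we get:

\medskip
\noindent$(*)$ {\em If $u'\in q_{j-1}(h)\cup q_j(h)\cup q_{j+1}(h)$ and
$|u'|\le4N$, then bit $n$ of $c'(u'^{-1}h,j)$ is stored over mark $n$ of
block $j$.}

\subsection{The simulating field}

For a site $i$ of block $j$, the letter $c(h,i)$ is the binary code of the
following list.
\begin{enumerate}
\item[(a)] $B$ copies of the {\it flag}. This is a bit, equal to $1$ exactly
when the address of $i$ is at most $20$ and $hz_j=\Gamma(N')$.
\item[(b)] The address of $i$ and the five clocks $hz_{j+l}$, $|l|\le2$.
\item[(c)] For each of the blocks $j-1,j,j+1$ and each of its two positions
over $i$, the {\it instruction}: whether this position is a station and, if
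so, the number and the definition of its wire.
\item[(d)] For each task of these three blocks, the contents of its two
positions over $i$.
\end{enumerate}
Tasks are listed in lexicographic order, and a final bit $1$ is appended. We
use a format of fixed length $O(\log N')$ which depends only on the
parameters. We call $c$ the {\it simulation} of $c'$.

The essential point is that the circuit of $f'$ is written in the
instructions, so it is not part of the rule obeyed by $c$. The proof of the
next statement is in the Appendix.

\begin{prop}\label{rule}
There is an integer $C_1$, depending only on $E$, with the following
property. For each choice of parameters there is a rule $f$ of range $R$,
with a circuit of size at most $(\log_2N')^{C_1}$, which is obeyed by the zero
field and by every simulation with these parameters.
\end{prop}

At time $h$, block $j$ is {\it dark} if the first $B$ bits of $c'(u^{-1}h,j)$
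are $0$ for all $u\in E$ with $|u|\le5N$. A site is {\it busy} if it lies
under a moving bit or is a mark of index greater than $B$. In the next lemma
the parameters and the circuit are fixed, and everything is taken at time
$h$.

\begin{lem}\label{local}
\begin{enumerate}
\item The letters of block $j$ are determined by $r_j$, its five clocks, and
the letters $c'(h,j+l)$, $|l|\le3$.
\item The letter $c'(h,j)$ is determined by the letters of blocks
$j-1,j,j+1$.
\item The busy sites of a block are determined by its five clocks. Those of
three consecutive blocks are covered by $B-1$ intervals of at most $s$ sites.
\item In a dark block, all bits stored over the marks $1,\dots,B$ are $0$,
and the letter of a site which is not busy is determined by its address and
the five clocks.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The inputs \eqref{input} involved are $c'(u^{-1}h,j+l)$ with $|l|\le2$
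and $|u^{-1}|\le2CN\le R'$. They are given by $f'$.

(2) Let $u$ be the representative of $q_j(h)$. By $(*)$ we can read
$c'(u^{-1}h,j+l)$ for $|l|\le1$. Now apply $f'(u,\cdot)$.

(3) The clocks determine the tasks and their progress. The moving bits of a
task occupy at most $s$ consecutive positions, and at most $5K$ tasks meet the
three blocks. The marks of index greater than $B$ give three more intervals.

(4) The only stations over mark $n\le B$ of block $j$ are input and output
stations for bit $n$ of letters $c'(u^{-1}h,j)$ with $|u|\le5N$. So they
store only zeros. A site which is not busy carries no other bits in (d), and
which bits are present depends only on the address and the clocks.
\end{proof}

\section{A minimal subshift}\label{tow}

From now on $G$ is a finitely generated closed subgroup of $E$. We fix a
sequence $(\gamma_k)_{k\ge0}$ in $G$ which is {\it admissible}, meaning that
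each of its tails generates a dense subgroup of $\ov G$. For example, one can
repeat a finite generating set periodically.

\subsection{Choice of the parameters}

Let $\alpha=2C_1+1$, let $k_0$ be a large integer, and put
$N_k=((k+k_0)!)^\alpha$ for $k\ge-1$. For $k\ge0$ put
$$R_k=7C^2N_{k-1},\qquad
M_k=\Big\lfloor\frac{(k+k_0)^\alpha}{42C^3}\Big\rfloor,\qquad
L_k=M_0\cdots M_{k-1},$$
so that $L_0=1$. The parameters $(R_k,M_k,M_{k+1},N_k,N_{k+1})$ satisfy
\eqref{par}, with $R'=R_{k+1}$. Let $f_k$ be the rule given by Proposition
\ref{rule}, and fix its circuit, of size $s_k$. We have
$$s_{k+1}\le\big(\alpha(k+k_0+2)^2\big)^{C_1}.$$
Since $\alpha>2C_1$, we can choose $k_0$ so that $M_k\ge(B+3)(s_{k+1}+20)$ for
every $k\ge0$. This is \eqref{room}, so each level can simulate the next. In
particular $M_k>100$.

We write $\Gamma_k=\Gamma(N_k)$ and $\Delta_k=\ov{\Delta(N_{k+1}^w)}$. Thus
$\Delta_k$ is an open normal subgroup of $\widehat E$ contained in
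$\ov\Gamma_{k+1}$. Every positive integer divides some $N_k$, so the
$\ov\Gamma_k$ form a basis of neighborhoods of $e$.

\subsection{Towers}

\begin{de}
A {\it tower} consists of the following objects, for all $k\ge0$.
\begin{enumerate}
\item A partition $\cP_k$ of $\Z$ into intervals of length $L_k$, called {\it
$k$-cells}, which refines $\cP_{k+1}$. The $(k+1)$-cell containing a $k$-cell
$I$ is its {\it parent}, and $\rho(I)\in[0,M_k)$ is the rank of $I$ in its
parent. We write $I+l$ for the $k$-cell $l$ places to the right of $I$.
\item A {\it phase} $\theta(I)\in\ov G$ for each $k$-cell $I$. If $J$ is the
parent of $I$, we require
$$\theta(I)=\theta(J)\gamma_k\ \text{ if }\rho(I)=1,\qquad
\theta(I)=\theta(J)\ \text{ otherwise.}$$
The {\it clock} of $I$ is $\theta(I)\Gamma_k\in E/\Gamma_k$.
\item A field $c_k$ obeying $f_k$, whose sites are the $k$-cells. We require
that $c_k$ be the simulation of $c_{k+1}$ in which the blocks are the
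$(k+1)$-cells $J$, with their clocks and with labels $\rho(J)$.
\end{enumerate}
The {\it letter} of a $k$-cell $I$ is $c_k(e,I)$. The {\it row} of the tower
is the sequence of letters of its $0$-cells.
\end{de}

Towers form a compact space in the product topology, since all the conditions
are closed. To see that they exist, take the partitions in which $0$ is
always a left endpoint. The ranks of the ancestors of a cell are then
eventually different from $1$, so phases can be defined as finite products of
the $\gamma_k$. Let $c_n$ be the zero field, define $c_{n-1},\dots,c_0$ by
simulation, and take a limit point as $n\to\infty$.

The address of a $k$-cell is its rank in its $(k+2)$-cell. So for a
$(k+1)$-cell $J$ with parent $H$, the definition of the flag gives:

\medskip
\noindent$(**)$ {\em If $J$ is not dark at time $e$, then $\rho(H)=0$,
$\rho(J)\le20$, and $\theta(H)\in u\ov\Gamma_{k+2}$ for some $u\in E$ with
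$|u|\le5N_k$.}
\medskip

From here on, ``dark'' and ``busy'' refer to time $e$.

\begin{lem}\label{read}
Let $x$ be the row of a tower and $I$ a $k$-cell.
\begin{enumerate}
\item The word $x|_I$ is determined by the letters of $I-4,\dots,I+4$ and the
clocks of all cells contained in them.
\item The letter of $I$ is determined by the restriction of $x$ to
$I-2,\dots,I+2$.
\item The restriction of $x$ to any interval of length $6L_k$ determines
$\cP_0,\dots,\cP_{k+1}$. The row determines the whole tower.
\end{enumerate}
\end{lem}

\begin{proof}
Statements (1) and (2) follow by induction on $k$ from Lemma \ref{local}(1)
and (2), because $M_k>4$. In (1), the label of a block is read from the
address in the letter that it encodes.

An interval of length $6L_k$ determines $\cP_k$ by induction, and it contains
five consecutive $k$-cells. By (2) we can read the address of the middle one,
and this gives $\cP_{k+1}$. So the row determines all partitions, letters and
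clocks. Elements of norm at most $1$ generate $E$, so the letters determine
the fields.

Finally, the phase of a cell is the phase of any ancestor multiplied on the
right by a known element. Every open normal subgroup contains $\ov\Gamma_n$
for large $n$. So the clocks of the ancestors determine the phase.
\end{proof}

Thus the rows form a subshift $Y$, homeomorphic to the space of towers. We
identify a row $x$ with its tower and write $\theta_x$ for its phases. An
element $g\in G$ acts on towers by keeping the partitions and making the
replacements
$$\theta(I)\longmapsto g\theta(I),\qquad c_k(h,I)\longmapsto c_k(hg,I).$$
This is a continuous action commuting with $\sigma$, so $G$ acts on $Y$ by
automorphisms.

\begin{lem}\label{quiet}
Let $J$ be a $(k+1)$-cell such that $J-2,\dots,J+2$ have the same parent $H$.
Then $\rho(J)$ and $\theta(H)\Delta_k$ determine the clocks of all cells in
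$J$ and the set of busy $k$-cells of $J$. If $J$ is dark, they also determine
the letters of the $k$-cells of $J$ which are not busy.
\end{lem}

\begin{proof}
As $\Delta_k$ is normal, these data determine modulo $\Delta_k$ the phases of
$J-2,\dots,J+2$ and of all their subcells. Hence they determine their clocks.
Apply Lemma \ref{local}(3) and (4).
\end{proof}

\subsection{Minimality}

\begin{prop}\label{minimal}
The subshift $Y$ has a unique minimal subset $X$. It is $G$-invariant, and
$(n,g)\mapsto\sigma^ng$ embeds $\Z\times G$ in $\Aut(X)$. Two points of $Y$
with the same partitions and phases agree on arbitrarily long intervals.
\end{prop}

\begin{proof}
Fix $k$. We need the following claim.

\medskip
\noindent{\bf Claim:} {\em Every tower has a $(k+2)$-cell $H$ with
$\rho(H)=2$ and $\theta(H)\in\Delta_k$.}
\medskip

Let $S_n$ be the set of products
$\gamma_n^{\epsilon_n}\cdots\gamma_{k+3}^{\epsilon_{k+3}}$, with
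$\epsilon_i\in\{0,1\}$, taken in the finite group $\ov G\Delta_k/\Delta_k$.
Then $S_n=S_{n-1}\cup\gamma_nS_{n-1}$. So $S_n$ is eventually a fixed set,
invariant under a tail of $(\gamma_n)$. By admissibility it is the whole
group. The phases of the $(k+3)$-cells in an $(n+1)$-cell of phase $\theta$
run through $\theta S_n$. For large $n$ one of them lies in $\Delta_k$, and
its subcell of rank $2$ proves the claim.

\medskip

Let $J$ be the subcell of rank $10$ of $H$. It is dark by $(**)$. By Lemma
\ref{local}(3) and \eqref{room}, it contains nine consecutive $k$-cells which
are not busy. Let $I$ be the middle cell of the first such run. By Lemmas
\ref{quiet} and \ref{read}(1), the row over $I$ is a word of length $L_k$
which does not depend on the tower. Lemma \ref{easy}(1) now gives $X$ and its
invariance. The choice of $I$ used only the partitions and the phases, which
proves the last assertion.

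If $\sigma^ng$ fixes a point, then it fixes its partitions, so every $L_k$
divides $n$ and $n=0$. It also fixes its phases, so $g=e$.
\end{proof}

\section{The automorphism group}\label{aut}

In this section we show that $X$ has no other automorphisms. The reason is
that a flag records a rare event, which cannot be seen from the lower levels.
An automorphism can therefore display a flag only near a place and a time
where it reads one.

Let $\omega_k(x)\in\Z/L_k\Z$ be the class of the left endpoints of the
$k$-cells of $x$. For $\Phi\in\Aut(X)$, the function
$\omega_k(\Phi x)-\omega_k(x)$ is continuous and $\sigma$-invariant. By
minimality it is a constant, which we denote by $\tau_k$.

\subsection{Flags cannot be created}

\begin{lem}\label{flag}
Let $\Phi\in\Aut(X)$ have radius at most $L_k$, and let $x\in X$. Let $J'$ be
a $(k+1)$-cell of $\Phi x$ whose clock is $\Gamma_{k+1}$ and whose letter has
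flag $1$. Let $J$ be the $(k+1)$-cell of $x$ containing a middle site of
$J'$. If $J-3,\dots,J+3$ have the same parent $H$, then one of $J-1,J,J+1$ is
not dark.
\end{lem}

\begin{proof}
Suppose that all three are dark, and put $s=s_{k+1}$. Consider the $B$
$k$-cells of $\Phi x$ which are the marks $1,\dots,B$ of $J'$. By $(*)$ with
$h=u'=e$, each of them carries a stored bit equal to $1$.

Enlarge each of these cells by $9L_k$ on both sides. The enlarged intervals
lie in the union of $J-1,J,J+1$, and the gaps between them have length
$(s+1)L_k$. By Lemma \ref{local}(3), the busy $k$-cells of $x$ in this union
are covered by $B-1$ intervals of length at most $sL_k$. So there is a mark
$I'$ whose enlargement meets no busy $k$-cell of $x$.

Now consider $x'=g\sigma^{aL_{k+2}}x\in X$, where $a\in\Z$ and $g\in G$. Up
to level $k+2$, the points $x$ and $x'$ have the same partitions, and so do
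$\Phi x$ and $\Phi x'$. Choose $a$ so that $H$ has nonzero rank in $x'$ and
the parent of $J'$ has nonzero rank in $\Phi x'$. This excludes at most two
classes of $a$ modulo $M_{k+2}$, and does not depend on $g$. Then choose $g$
so that $\theta_{x'}(H)\Delta_k=\theta_x(H)\Delta_k$. By $(**)$, the cells
$J-1,J,J+1$ are dark in $x'$, and $J'$ is dark in $\Phi x'$.

By Lemmas \ref{quiet} and \ref{read}(1), the points $x$ and $x'$ agree within
distance $3L_k$ of $I'$. Hence $\Phi x$ and $\Phi x'$ agree on
$I'-2,\dots,I'+2$. By Lemma \ref{read}(2), $I'$ has the same letter in both.
But in $\Phi x'$ all its stored bits are $0$, by Lemma \ref{local}(4). This
is a contradiction.
\end{proof}

\subsection{Determination of the automorphisms}

\begin{thm}\label{rigid}
We have $\Aut(X)=\langle\sigma\rangle\times G$.
\end{thm}

\begin{proof}
Let $\Phi\in\Aut(X)$. For each $k$ choose $y_k\in X$ in which $[0,L_{k+3})$
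is a cell and the $(k+2)$-cell $H_k=[0,L_{k+2})$ has its phase in
$\ov\Gamma_{k+2}$. Such a point is obtained from any point of $X$ by applying
a shift and an element of $G$. The subcells of ranks $10$ and $20$ of $H_k$
have clock $\Gamma_{k+1}$ and flag $1$.

\medskip
\noindent{\it Step 1: the partitions.} Let $k$ be large and
$x=\Phi^{-1}y_k$. The two subcells just mentioned correspond, as in Lemma
\ref{flag}, to cells $J$ and $J+10$ of $x$. At least one of these has the same
parent as its three neighbors on each side. So $x$ has a $(k+1)$-cell which is
not dark and whose left endpoint lies in $[8L_{k+1},22L_{k+1}]$. By $(**)$,
some $(k+3)$-cell of $x$ begins within $25L_{k+1}$ of $0$. Hence $\tau_{k+3}$
is the class of an integer $n_k$ with $|n_k|\le25L_{k+1}$.

Now $n_{k+1}\equiv n_k\pmod{L_{k+3}}$ and
$|n_{k+1}-n_k|\le50L_{k+2}<L_{k+3}$. So $n_k$ is eventually constant. After
composing $\Phi$ with a power of $\sigma$, we may assume that $\Phi$ preserves
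all partitions.

\medskip
\noindent{\it Step 2: the phases.} The map
$$\kappa(x)=\theta_{\Phi x}(\{0\})\,\theta_x(\{0\})^{-1}\in\ov G$$
is continuous. Since $x$ and $\Phi x$ have the same partitions,
$\theta_{\Phi x}(I)=\kappa(x)\theta_x(I)$ whenever $I$ and $\{0\}$ have a
common ancestor. By compactness, every nested sequence of partitions occurs in
$X$. So there is a point $x$ whose cells containing $0$ exhaust $\Z$. The map
$\kappa$ is constant on its orbit, hence on $X$. Thus
$\theta_{\Phi x}=\kappa\theta_x$ for all $x$, with a fixed $\kappa\in\ov G$.

\medskip
\noindent{\it Step 3: $\kappa$ belongs to $G$.} For large $k$, apply Lemma
\ref{flag} to $x=\Phi^{-1}y_k$ and the subcell $J=J'$ of rank $10$ of $H_k$.
By $(**)$ there is $u_k\in E$ with $|u_k|\le5N_k$ and
$\theta_x(H_k)\in u_k\ov\Gamma_{k+2}$. Since
$\kappa\theta_x(H_k)\in\ov\Gamma_{k+2}$, we get
$$\kappa^{-1}\in u_k\ov\Gamma_{k+2}.$$
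Therefore $u_k^{-1}u_{k+1}\in\Gamma_{k+2}$. Its norm is at most
$5N_{k+1}+5C^2N_k<N_{k+2}$, so it is trivial by Lemma \ref{group}(2). Thus
$u_k$ is eventually constant, and it equals $\kappa^{-1}$. As $G$ is closed,
$\kappa\in\ov G\cap E=G$.

\medskip

The automorphism $\kappa^{-1}\Phi$ preserves partitions and phases. By
Proposition \ref{minimal} and Lemma \ref{easy}(2), it is the identity.
\end{proof}

\section{Complexity of the subshift}\label{com}

By Stirling's formula,
\begin{equation}\label{growth}
\log N_k\sim\log L_k\sim\alpha k\log k.
\end{equation}
In particular $L_{k+1}=L_k^{1+o(1)}$, so it suffices to estimate $P_X$ along
$(L_k)$. Fix $x\in X$ whose cells containing $0$ exhaust $\Z$. Every word of
$X$ occurs in $x$. A word of length $L_k$ lies in two adjacent $k$-cells. By
Lemma \ref{read}(1), it is determined by:
\begin{enumerate}
\item[(i)] its offset, which takes $L_k$ values;
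\item[(ii)] the letters of ten consecutive $k$-cells;
\item[(iii)] the clocks of the cells contained in these ten.
\end{enumerate}

\subsection{The polynomial bound}

\begin{thm}\label{main}
For every finitely generated virtually nilpotent group $G$ there is an
infinite minimal subshift $X$ of polynomial complexity with
$\Aut(X)=\langle\sigma\rangle\times G$.
\end{thm}

\begin{proof}
By Lemma \ref{embed}, Proposition \ref{minimal} and Theorem \ref{rigid}, only
the complexity remains to be bounded. The letters in (ii) have
$O(\log N_{k+1})$ bits. The clocks in (iii) are determined by the phases of
the ten cells modulo $\Delta_k$, which has index $|F|N_{k+1}^{wm}$. So
$P_X(L_k)\le L_kN_{k+1}^{O(1)}=L_k^{O(1)}$ by \eqref{growth}.
\end{proof}

\subsection{Computation of the exponent}

The subgroups $\Gamma_k$ need not be normal. So two adjacent clocks may carry
much more information than one. To avoid this loss, we let each jump
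$\gamma_k$ affect only one prime.

\begin{thm}\label{sharp}
Let $U$ be a graded group of homogeneous dimension $D$. There is a minimal
subshift $X$ with $\Aut(X)=\langle\sigma\rangle\times U$ and
$$\lim_{n\to\infty}\frac{\log P_X(n)}{\log n}=D+1.$$
\end{thm}

\begin{proof}
Take $G=E=U$. Choose primes $\ell_k$ and indices $1\le i_k\le m$ so that every
pair $(\ell,i)$ occurs infinitely often, while only $o(\log k)$ distinct
primes occur among $\ell_0,\dots,\ell_k$. Let $N_k^*$ be the largest divisor
of $N_k$ prime to $\ell_k$, and put
$$\gamma_k=\delta_{N_k^*}(\be_{i_k})\in\Gamma(N_k^*).$$

This sequence is admissible. Indeed, $U/\Delta(n)$ is the product of the
groups $U/\Delta(\ell^a)$ over the exact prime power divisors $\ell^a$ of $n$.
If $n\mid N_k$, then $\gamma_k$ is trivial in the factors with
$\ell\ne\ell_k$. In the factor with $\ell=\ell_k$ it is a unit multiple of
$\be_{i_k}$. Now use Lemma \ref{group}(5).

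Write $N_{k,\ell}$ for the $\ell$-part of $N_k$. Since $\Gamma_k$ is the
intersection of the $\Gamma(N_{k,\ell})$, a comparison of indices gives
$$U/\Gamma_k=\prod_{\ell\le k+k_0}U/\Gamma(N_{k,\ell}).$$
So a clock has one component for each prime. By Legendre's formula,
$N_{k,\ell}\le2^{\alpha(k+k_0)}$.

We first count (ii). The ten letters are determined by one address, the clocks
of six consecutive $(k+1)$-cells, and a bounded number of moving and stored
bits. Two adjacent $(k+1)$-cells $J,J+1$ of $x$ have a common ancestor, and
the first and last subcells of any cell inherit its phase. Hence
$\theta(J+1)$ equals $\theta(J)$ or $\theta(J)\gamma_j^{\pm1}$ for some
$j\ge k+1$. So their clocks differ at most in the component $\ell_j$. There
are $N_{k+1}^D$ choices for the first clock, and then $2^{O(k)}$ choices for
each of the others. In all, (ii) takes at most $N_{k+1}^D2^{O(k)}$ values.

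Next we count (iii), given (ii). The ten cells have at most two parents. A
$j$-cell inside such a parent $J$ has clock
$$\theta(J)\gamma_k^{\epsilon_k}\cdots\gamma_j^{\epsilon_j}\Gamma_j,$$
with known exponents. If $\ell\notin\{\ell_0,\dots,\ell_k\}$, its component at
$\ell$ is $\theta(J)\Gamma(N_{j,\ell})$, which is determined by the clock of
$J$. For each of the other $o(\log k)$ primes it suffices to know $\theta(J)$
modulo $\Delta(N_{k,\ell}^w)$, and this takes $2^{O(k)}$ values. So (iii)
takes $2^{o(k\log k)}$ values. By \eqref{growth},
$$P_X(L_k)\le L_kN_{k+1}^D2^{o(k\log k)}=L_k^{D+1+o(1)}.$$

For the lower bound, the restriction of a point to $[0,6L_k)$ determines
$\omega_k$ and the letter of the third $k$-cell contained in this interval,
by Lemma \ref{read}. That letter contains the clock of its parent. The shift
acts transitively on the values of $\omega_k$. The group $U$ fixes $\omega_k$
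and acts transitively on the clocks. Hence
$P_X(6L_k)\ge L_kN_{k+1}^D=L_k^{D+1+o(1)}$.
\end{proof}

\section{Discussion about the realization problem}\label{dis}

\begin{cor}\label{iff}
A finitely generated virtually torsion-free group is isomorphic to
$\Aut(X)/\langle\sigma\rangle$ for some infinite minimal subshift $X$ of
polynomial complexity if and only if it is virtually nilpotent.
\end{cor}

\begin{proof}
One direction is Theorem \ref{main}. Conversely, take a torsion-free subgroup
of finite index in $\Aut(X)/\langle\sigma\rangle$. As $\sigma$ has infinite
order, the preimage of this subgroup in $\Aut(X)$ is finitely generated and
torsion-free. It is virtually nilpotent by Theorem \ref{known}(1).
\end{proof}

\begin{cor}\label{threshold}
For every $d\ge1$ there is a minimal subshift with
$$P_X(n)=n^{(d+1)(d+2)/2+2+o(1)}$$
whose automorphism group is finitely generated, torsion-free, and not
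virtually nilpotent of step at most $d$. Thus the exponent in Theorem
\ref{known}(2) cannot be increased.
\end{cor}

\begin{proof}
Let $U$ be the group of pairs $(a,p)$, where $a\in\Z$ and $p\in\Z[T]$ has
degree at most $d$, with the law
$$(a,p)(a',p')=\big(a+a',\ p(T)+p'(T+a)\big).$$
Give weight $1$ to $a$ and weight $d+1-j$ to the coefficient of $T^j$. Then
$U$ is graded and torsion-free, and $D=1+(d+1)(d+2)/2$. A subgroup of finite
index contains $(n,0)$ and $(0,nT^d)$ for some $n\ge1$. Taking the commutator
of the latter with the former $d$ times gives a nonzero constant polynomial.
So the subgroup has step greater than $d$. Apply Theorem \ref{sharp}.
\end{proof}

For $d=1$ the group $U$ is the Heisenberg group. Its generators $g,h$ satisfy
$[g,h]^{n^2}=[g^n,h^n]$. So $[g,h]$ is a distorted automorphism of infinite
order of a minimal subshift.

For a group which is not graded, our exponent depends on the ambient group
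$E$, and we do not know the best value.

\begin{ques}
Does Theorem \ref{sharp} hold for every finitely generated virtually nilpotent
group, with $D$ its degree of growth?
\end{ques}

\section{Appendix}

\noindent{\it Proof of Proposition \ref{rule}.} Let $|g|\le R$. We describe
how to obtain $c(gh,i)$ from $g$ and the three letters $c(h,i-1)$, $c(h,i)$,
$c(h,i+1)$.

The address and the instructions do not change. The clocks are multiplied on
the left by $g$, and the flag is recomputed. By Lemma \ref{group}(3), the
clocks give the lists of the relevant tasks at times $h$ and $gh$, together
with their progress.

Let $(gu,gu')$ be a task at time $gh$ of a block $j$, and let $p$ be one of
its positions over $i$. If its progress is $0$, the content is empty.
Otherwise $|gu|\le2N-CR$ and $|gu'|\le5N-CR$. By Lemma \ref{group}(1), the
pair $(u,u')$ is then a task of block $j$ at time $h$, and its progress
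$t=t(u,u')$ differs from $t(gu,gu')$ by at most $1$. The two tasks have the
same input \eqref{input}, because
$$(gu)^{-1}gh=u^{-1}h,\qquad(gu')^{-1}gu=u'^{-1}u.$$
So their wires have the same values. The three letters contain the
instructions and the contents of the positions $p-1,p,p+1$ of $(u,u')$,
whenever these exist. If the progress is unchanged, we keep the content. Two
cases remain.

\medskip
\noindent{\it The progress becomes $t+1$.} Put $a=t+1-p$. Position $p-1$ has
a moving bit at progress $t$ exactly when $1\le a\le s$ and $p_a<p$. In that
case this bit is the new moving bit of $p$. Otherwise $p$ gets a moving bit
only if it is the station of wire $a$, which its instruction tells us. The
value is then found as follows.
\begin{itemize}
\item If wire $a$ is a Boolean function of earlier wires $a'$, then
$t=p+a-1\ge p+a'$. So the arguments are already stored at $p$.
\item If it is a bit of $v=u'^{-1}u$, we compute it from $u$ and $u'$.
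\item If it is bit $n$ of $c'(u^{-1}h,j+l)$, then $i$ is mark $n$ of block
$j+l$. Since $u\in q_j(h)$ and $|u|\le2N$, statement $(*)$ for block $j+l$
shows that this bit is stored in $c(h,i)$. It belongs to the task $(u_0,u)$,
where $u_0$ is the representative of $q_{j+l}(h)$.
\end{itemize}
The only bit which may have to be newly stored at $p$ is the value of wire
$a$. This happens when the instruction names $a$ as its wire or as an
argument. Then $p_a\le p$, so this value is the new moving bit.

\medskip
\noindent{\it The progress becomes $t-1$.} We delete the stored value of wire
$t-p$, if there is one. Put $a=t-1-p$. If $p=6M-1$, then $a\le0$ and there is
no moving bit. If $p+1$ is the station of wire $a$, there is none either. In
all other cases the new moving bit of $p$ is the old moving bit of $p+1$, if
there is one.

\medskip

This procedure refers to $f'$ only through the instructions in the three
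letters. It consists of a bounded number of the operations in Lemma
\ref{group}(4), of integer arithmetic and of bit selections, all on strings of
length $O(\log N')$. So it is computed by a circuit of size
$(\log_2N')^{O(1)}$, with constants depending only on $E$. We make the circuit
return the zero letter when the last bit of the middle letter is $0$, which
never happens in a simulation. The rule $f$ defined by this circuit has the
required properties. \hfill$\square$

\end{document}
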